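\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\clm}[2]{\medskip\noindent(#1) \emph{#2}\medskip}

\title{Cycles through $k$ edges in signed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Lov\'asz--Woodall conjecture: any $k$ independent edges of a $k$-connected graph lie on a cycle unless they form an odd edge-cut. We use it to extend, from two edges to $k$, the DeVos--Nurse characterization of when all cycles through prescribed edges of a signed graph have the same sign. For arbitrary signatures the extension needs connectivity $2k$, which is best possible for every $k\ge3$.
\end{abstract}

\section{Introduction}

All graphs are finite and have no loops; they may have parallel edges unless they are called simple. In a \emph{signed graph} each edge has a sign, and the sign of a path or cycle is the product of the signs of its edges. A signed graph is \emph{balanced} if no cycle is negative, and its \emph{frustration index} is the least number of edges whose removal makes it balanced. An \emph{$S$-cycle} is a cycle containing the edge set $S$. Extending a term of DeVos and Nurse \cite{DN}, we call $S$ \emph{tied} if all $S$-cycles have the same sign.

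If $G-S$ is balanced, then $S$ is tied. Edges that lie on no $S$-cycle may be ignored here, and parity can create such edges. Let $S$ consist of $k\ge2$ independent edges, none parallel to another edge, and let $f\notin S$ be an edge. Then $S\cup\{f\}$ forms some number $j$ of disjoint paths; let $P$ be the one containing $f$. Call $f$ \emph{blocked} if $j$ is odd, $j\ge3$, and $G$ becomes disconnected when we delete $S$, the inner vertices of $P$, and all edges joining the ends of $P$. Let $B$ be the set of blocked edges.

Answering a question of Zaslavsky, DeVos and Nurse \cite{DN} determined the tied pairs of edges in a 3-connected signed graph. For two independent edges, their theorem says that $S$ is tied exactly when $G-S-B$ is balanced. We extend this to any number of edges.

\begin{theorem}\label{main}
Let $k\ge3$, let $G$ be a $(k+1)$-connected signed graph, and let $S$ be a set of $k$ independent edges, none parallel to another edge. Let $\varphi$ be the frustration index of $G-S$, and assume one of the following:
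\begin{enumerate}[(i)]
\item $\varphi\le1$,
\item $G$ is $(k+\varphi+1)$-connected,
\item $G$ is $2k$-connected.
\end{enumerate}
Then $S$ is tied if and only if $G-S-B$ is balanced. In cases (ii) and (iii), $B=\emptyset$.
\end{theorem}

The bound in (iii) is best possible. Let $S$ be a perfect matching in $K_{2k}$, with every edge negative. This graph is $(2k-1)$-connected, no edge is blocked, and $G-S$ has a negative triangle, yet every $S$-cycle has length $2k$ and is positive. So for $k\ge3$, unlike $k=2$, the conclusion fails if we assume only $(k+1)$-connectivity. We do not classify the further exceptions that occur when (i)--(iii) all fail.

DeVos and Nurse note that doubling an edge, with one copy of each sign, turns their theorem into Lov\'asz's theorem on cycles through three edges \cite[6.67]{L2}. The same device turns case (i) into a conjecture of Lov\'asz \cite{L1} and Woodall \cite{W}. Most of this paper is a proof of that conjecture.

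\begin{theorem}\label{LW}
Let $k\ge2$ and let $L$ be a set of $k$ independent edges in a simple $k$-connected graph $G$. If $k$ is even or $G-L$ is connected, then $G$ has an $L$-cycle.
\end{theorem}

The cases $k=3,4,5$ are due to Lov\'asz \cite{L2}, Erd\H{o}s and Gy\H{o}ri \cite{EG}, and Sanders \cite{S}. H\"aggkvist and Thomassen \cite{HT} obtained the cycle in $(k+1)$-connected graphs. Kawarabayashi \cite{K} covered $L$ by at most two disjoint cycles and outlined a programme for the full conjecture; we know of no published completion. On the signed side, Kano and Yamaguchi \cite{KY} made the two-edge theorem algorithmic and treated labels in groups of exponent two. Bondy and Lov\'asz \cite{BL} proved an analogue of Theorem~\ref{main} for prescribed vertices, and Joos \cite{J} proved related parity results at connectivity $50k$.

Our main tool is Woodall's hopping technique \cite{W}, as developed in \cite{HT,K,KP}. Lemmas~\ref{hop} and~\ref{two} are versions of his lemma, which we prove in the form we need. Passing to an edge-maximal counterexample is in the spirit of the Bondy--Chv\'atal closure, and our oriented ears were suggested by longest-cycle arguments for digraphs, such as Ghouila-Houri's.

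\section{Reduction to unsigned graphs}

To \emph{switch} at a vertex set $X$ is to reverse the signs of the edges with exactly one end in $X$. This changes the sign of no cycle. It is standard that the frustration index is the least number of negative edges attainable by switching. In this section we assume Theorem~\ref{LW}, and $G$ and $S$ are as in the first sentence of Theorem~\ref{main}.

\begin{observation}\label{blocked}
An edge $f\notin S$ lies on an $S$-cycle if and only if it is not blocked. If $G$ is $(k+2)$-connected, then no edge is blocked.
\end{observation}

\begin{proof}
Take $j$ and $P$ as in the definition, and let $u,v$ be the ends of $P$. Delete the $k+1-j$ inner vertices of $P$, add an edge $uv$, and let $G^*$ be the underlying simple graph. It is $j$-connected, and $j\ge2$. Let $L$ consist of $uv$ and the edges of $S$ outside $P$. Then $f$ lies on an $S$-cycle exactly when $G^*$ has an $L$-cycle. If $f$ is not blocked, Theorem~\ref{LW} gives such a cycle. If $f$ is blocked, then $L$ is an odd edge-cut of $G^*$, so there is none. If $G$ is $(k+2)$-connected, then $G^*$ is $(j+1)$-connected and $G^*-L$ is connected.
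\end{proof}

\begin{observation}\label{low}
If (i) or (ii) holds and $S$ is tied, then $G-S-B$ is balanced.
\end{observation}

\begin{proof}
We may assume $\varphi\ge1$. Switch so that the set $N$ of negative edges outside $S$ has size $\varphi$. As $G-S$ is connected, so is $G-S-N$; otherwise switching at a component would shrink $N$. Since $G-N$ is $k$-connected, it has an $S$-cycle. Hence no $S$-cycle contains exactly one edge of $N$. Let $f\in N$. In case (i), Observation~\ref{blocked} gives $f\in B$, as required. In case (ii), $G-(N-f)$ is $(k+2)$-connected and so has an $S$-cycle through $f$, a contradiction.
\end{proof}

\section{Proofs}

We write $N(W)$ for the set of vertices outside $W$ with a neighbour in $W$. An edge \emph{meets} $W$ if it has an end in $W$. Given an edge set $L$, the ends of its edges are \emph{terminals}.

Suppose we have chosen some disjoint paths in $G-L$, called \emph{segments}, a nonempty set $F_0$ of \emph{sources}, and a set of \emph{free} vertices, with no vertex playing two of these roles. A \emph{search} is a sequence $F_0\subset F_1\subset\dots\subset F_n=F$. A vertex of a segment is \emph{marked at time $t$} if it has a neighbour in $F_t$. Each $F_{t+1}$ arises from $F_t$ by one of these steps.
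\begin{enumerate}[(S1)]
\item Add a free nonterminal that has a neighbour in $F_t$.
\item Choose two marked vertices of a segment and add all vertices strictly between them.
\item Choose $uu'\in L$ with both ends free and outside $F_t$, where $u$ has a neighbour in $F_t$, and add $u'$. We call $u$ a \emph{gate}.
\end{enumerate}
If a segment has at least two vertices marked at time $t$, its subpath from the first to the last is an \emph{interval of time $t$}. The search is \emph{complete} if no step enlarges $F$. In that case each segment contains at most two vertices of $N(F)$.

A path $P$ is \emph{ready} at its end $x$ if there is a time $t$ such that $x$ has a neighbour in $F_t$, $P$ contains every interval of time $t-1$, and $P$ contains no source, no free vertex of $F_t$, and no gate of the first $t$ steps.

\begin{lemma}\label{hop}
Let $P$ be ready at $x$ at time $t$, and let $y$ be its other end. Then there is a path $P'$ from a source to $y$ with the following properties.
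\begin{enumerate}[(a)]
\item Each vertex of $P$ missing from $P'$ is an inner vertex of an interval of time $t-1$, and each missing edge lies in such an interval.
\item Each new edge meets $F_t$. Each new vertex other than that source is a free vertex of $F_t$ or a gate, and if it is a terminal then $P'$ contains its edge of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $t$, and may assume that $x$ has no neighbour in $F_{t-1}$. Let $v\in F_t$ be a neighbour of $x$. If $t=0$, add $xv$ to $P$. If $v$ was added by (S1) or (S3), extend $P$ to $v$, and in the latter case on to its gate. The result is ready at time $t-1$.

Otherwise $v$ is an inner vertex of an interval $J\subseteq P$ of time $t-1$. Note that $x\notin J$, as $x$ is an end of $P$ and has no neighbour in $F_{t-1}$. Let $e$ be the edge of $P$ leaving $v$ towards $x$, and let $i\le t-1$ be least such that $e$ lies in an interval of time $i$. Walk from $v$ towards $x$ to the first vertex $x_1\ne v$ marked at time $i$. No edge of $P[v,x_1]$ lies in an interval of time $i-1$, since such an interval would have an end strictly between $v$ and $x_1$. Delete the edges and inner vertices of $P[v,x_1]$ and add $xv$. The new path is ready at $x_1$ at time $i$.
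\end{proof}

\begin{lemma}\label{tight}
Let $a\in W\subseteq V(G)$, and suppose that $|N(W')|\ge|N(W)|$ whenever $a\in W'\subseteq W$. Let $P$ be a path avoiding $a$, with distinct ends $x\in N(W)$ and $y\notin W$, whose edge at $x$ does not meet $W$. Then there is a path from $a$ to $y$ whose edges not meeting $W$ are exactly those of $P$.
\end{lemma}

\begin{proof}
Take $L=\emptyset$. As segments take the maximal nontrivial subpaths of $P$ all of whose edges meet $W$; say there are $j$. Each has both ends in $N(W)$, and none contains $x$. Let the vertices of $W-a$ outside $P$ be free. Run a complete search from $a$ using only edges that meet $W$, and put $W'=F\cap W$. Each vertex of $N(W')$ is either one of at most $2j$ vertices of $N(F)$ on segments, or one of the $|N(W)|-2j$ vertices of $N(W)$ that are not ends of segments. By hypothesis all these vertices occur, so $x\in N(W')$. Now apply Lemma~\ref{hop}.
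\end{proof}

\begin{proof}[Proof of Theorem~\ref{LW}]
Suppose $G$ is a counterexample. We may assume that joining any two nonadjacent vertices creates an $L$-cycle. By $k$-connectivity,
\begin{equation}\tag{$*$}
|N(W)|\ge k\quad\text{if $W\neq\emptyset$ contains at most one end of each edge of $L$.}
\end{equation}
A path or cycle is \emph{admissible} if it contains the edge of $L$ at each of its terminals. Let $h$ be the greatest number of edges of $L$ on an admissible cycle, and put $r=k-h\ge1$. Admissible cycles with $h$ edges of $L$ are \emph{optimal}. If no admissible cycle meets $L$, we take $h=0$ and use the null graph instead. The claims below hold for every optimal cycle $H$ and every $m\in L\setminus E(H)$.

We grow a subgraph $M$ of $G-V(H)$, starting from $m$ with an arbitrary orientation. Each edge of $L$ in $M$ will have a tail and a head. The \emph{classes} of $M$ are the set $T^-$ of tails, the set $T^+$ of heads, and the singletons of the other vertices. An \emph{ear} is a path in $G-V(H)$ of length at least two that meets $M$ only in its ends, has its ends in different classes, and contains the edge of $L$ at each inner terminal. While there is an ear $R$, name its ends $u\notin T^-$ and $v\notin T^+$, orient $R$ from $u$ to $v$, and add it to $M$. In the end $M$ is either the edge $m$ or 2-connected. A \emph{link} is an admissible path in $M$ containing an edge of $L$.

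\clm{1}{Any two vertices in different classes are joined by a link.}

Assume this holds before $R$ is added. Let $z$ be an inner vertex of $R$, and let $z'$ be in another class. Suppose first that $z'$ is also an inner vertex, say after $z$. If $z$ is a tail or $z'$ is a head, use $R[z,z']$. Otherwise use $R[z,u]$, a link from $u$ to $v$, and $R[v,z']$. Now suppose $z'$ is an old vertex. If $z$ is a tail, follow $R$ to $v$ and, unless $z'=v$, continue along a link to $z'$. If $z$ is a head, do the same with $u$. Otherwise follow $R$ to an end in a different class from $z'$, and continue along a link. This proves (1). In particular, if $h=0$ then there is no ear and $M=m$.

\medskip
Let the segments be the components of $H-L$, and let all vertices outside $H\cup M$ be free. In a \emph{run} we perform one search from each class, interleaving the steps in any order until none is possible. We require that no vertex is added by two searches, and that (S3) is applied to each edge at most once. Let $F_c$ be the final set of class $c$, and abbreviate $F_{T^\pm}$ to $F^\pm$.

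\clm{2}{Different classes do not mark distinct vertices of one segment. Every edge between $F_c$ and $F_d$, with $c\ne d$, has both ends in $M$.}

Suppose $c$ marks $x$ at time $t$ of its search, and $d$ marks $x'\ne x$ in the same segment at time $t'$ of its search, with $t+t'$ minimum. Then this segment contains no interval of $c$ of time $t-1$ and none of $d$ of time $t'-1$, and no segment contains one of each. Delete from $H$ the part of the segment between $x$ and $x'$, and apply Lemma~\ref{hop} at each end in turn. We obtain a path from $c$ to $d$ that contains $L\cap E(H)$ and has no inner vertex in $M$. With a link it forms an admissible cycle with more than $h$ edges of $L$, a contradiction. This argument also applies to unfinished runs.

Next let $v\in F_c$ and $v'\in F_d$ be adjacent and not both in $M$. Trace each back through steps (S1) and (S3) to a vertex of $M\cup H$. If both traces end in $M$, they form an ear together with $vv'$. So we may assume the trace from $v$ ends at $z\in V(H)$. Stop the search from $c$ just after it adds $z$, and extend the search from $d$ along this trace. Now $d$ marks $z$, which lies between two vertices marked by $c$. This contradicts the first assertion, and proves (2).

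\medskip
A class \emph{owns} a segment if it marks at least two of its vertices. By (2), no other class then marks that segment, and an unowned segment has at most one marked vertex. Moreover each segment has at most two vertices in $N(F_c)$, and every free vertex in $N(F_c)$ is a gate.

Let $I$ be the set of gates, and let $C$ be the set of marked vertices in unowned segments. Let $Y$ be the set of nonterminals of $M$ that own a segment, and $Z$ the set of its other nonterminals. Let $T^\pm$ own $n^\pm$ segments. Put $\rho=|L\cap E(M)|$ and $W^\pm=F^\pm\cup\bigcup_{z\in Z}F_z$.

\clm{3}{We have $n^-=n^+=:p$ and $k=r+|Y|+|C|+2p=|N(W^\pm)|$. Every edge of $L$ outside $H\cup M$ has a gate, every segment has a marked vertex, each $y\in Y$ owns exactly one segment, and $I\cup Y\cup C\subseteq N(W^-)\cap N(W^+)$. If $h\ge1$ then $p\ge1$. Finally, $F_y=\{y\}$ for each $y\in Y\cup Z$.}

By $(*)$,
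\[
k\le|N(W^\pm)|\le\rho+|I|+|Y|+|C|+2n^\pm .
\]
Also $\rho+|I|\le r$ and $|Y|+|C|+n^-+n^+\le h$. Adding the two displayed bounds shows that equality holds everywhere, which gives the first two sentences. If $h\ge1$ and $p=0$, then the $k-\rho$ vertices of $I\cup Y\cup C$ separate $W^-\cup W^+$ from a terminal of $H$ outside $C$, which is impossible. If $y\in Y\cup Z$, then $h\ge1$. The set $F_y-y$ has at most $1+|I|+|C|$ neighbours, plus two if $y\in Y$. This is less than $k$, so the set is empty by $(*)$.

\clm{4}{$M$ contains all $r$ edges of $L$ outside $H$. In particular, $h\ge1$ and there are no gates.}

Suppose not. No free terminal is adjacent to a vertex $y\in Y\cup Z$, since otherwise some run has $F_y\ne\{y\}$. So in every run each gate has neighbours in both $F^-$ and $F^+$. Let $T^-$ and then $T^+$ perform (S1) and (S2) as long as possible, reaching sets $\hat F^\pm$ that own $\hat n^\pm$ segments. We finish this run in three ways.

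First let $T^-$ make all the steps it can. It must use every edge of $L$ outside $H\cup M$, since each such edge eventually has a gate adjacent to $F^-$. Thus $F^+=\hat F^+$, and the set $I$ of gates lies in $N(\hat F^+)$. Let $U$ be the set of vertices reachable from the other ends of these edges by paths avoiding $H$, $M$, $I$ and $\hat F^\pm$.

Second, let $T^+$ add all of $U$, using the gates $I$. Then $F^-=\hat F^-$, so $I\subseteq N(\hat F^-)$. Hence, third, we may instead let $T^-$ add all of $U$, and then $F^+=\hat F^+$.

Applying (2) to the last two runs gives $N(U)\subseteq I\cup V(H)$. Applying (3) to them gives $\hat n^-\ge\hat n^+$ and $\hat n^+\ge\hat n^-$, so in neither run does $T^-$ or $T^+$ come to own a further segment. A segment with two vertices in $N(U)$ would therefore be owned by both $\hat F^-$ and $\hat F^+$, contrary to (2). Thus $|N(U)|\le|I|+h<k$, contrary to $(*)$. This proves (4).

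\medskip
Orient $H$ and number its $h\ge2p\ge2$ segments cyclically. Let $s_j,t_j$ be the first and last vertices of segment $j$, and let $x_j,y_j$ be its first and last marked vertices. Put $e_j=t_js_{j+1}\in L$. Call $e_i$ \emph{movable} if $x_i\ne t_i$, $y_{i+1}\ne s_{i+1}$, and no class owns both segments $i$ and $i+1$. A movable edge exists: start at a segment owned by $T^-$ whose successor is not, and go forward as long as the next segment has $y_j=s_j$.

\clm{5}{$r=1$.}

Let $e_i$ be movable. There are classes $c\ne d$ such that $c$ marks a vertex $x\ne t_i$ of segment $i$, and $d$ marks a vertex $x'\ne s_{i+1}$ of segment $i+1$. Otherwise, by (3), both segments are unowned and are marked only by a single $z\in Z$, and then $W^--z$ violates $(*)$. Choose $x$ and $x'$ marked as early as possible.

Delete the edges and inner vertices of $H[x,x']$, the arc containing $e_i$. The remaining path is ready at both ends. Lemma~\ref{hop} first gives a path $P_1$ from $d$ to $x$, and then a path from $d$ to $c$. Adding a link gives an admissible cycle $H'$ that has lost only $e_i$ among the edges of $L$. So the link has exactly one edge of $L$, and $H'$ is optimal.

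Suppose $r\ge2$. By (4) for $H'$ and $e_i$, some 2-connected subgraph of $G-V(H')$ contains $e_i$ and an edge of $L\cap E(M)$. So $G-V(H')$ has two disjoint paths from the ends of $e_i$ to $M$, each meeting $M$ only in its last vertex. On each, take the last vertex outside the union of the sets $F_c$ over all classes. This vertex is some $x_j$ or $y_j$. By Lemma~\ref{hop}(a) it is an inner vertex of $H[x,x']$, so the two vertices are $y_i$ and $x_{i+1}$. Hence $c$ owns segment $i$ and $d$ owns segment $i+1$. By (2), the two paths continue within $F_c$ and $F_d$ to vertices of $c$ and $d$ outside $H'$. So neither class is a singleton, and by symmetry we may take $c=T^-$ and $d=T^+$.

The link is therefore an edge $a_1b_1\in L$ with tail $a_1$. The path from $x_{i+1}$ runs through $F^+\setminus V(H')$ to the head $b_2$ of another edge $a_2b_2\in L$. Let $P_2$ be the union of this path, $H[x,x_{i+1}]$ and $P_1$. Then $P_2$ is a path from $b_1$ to $b_2$ with no inner vertex in $M$. It contains $L\cap E(H)$ and all intervals of $T^-$, and it contains no free vertex of $F^-$.

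Let $A\subseteq T^-\cup Z$ be the smallest set that contains $a_2$, every vertex of $Z$ adjacent to $A$, and the tail of every edge of $L\cap E(M)$ whose head is adjacent to $A$ and differs from $b_1$. By construction, $G[V(M)]-\{a_1,b_1\}$ contains an admissible path from $b_2$ to each vertex of $A$. Run a complete search from $A\cap T^-$ alone, with final set $F'\subseteq F^-$, and put $W=F'\cup A$.

If $a_1\in N(W)$, extend $P_2$ by $b_1a_1$. A further edge, or Lemma~\ref{hop}, turns this into a path from $b_2$ to a vertex of $A$, with no inner vertices in $M$ except $a_1,b_1$. Closing it within $G[V(M)]$ gives an admissible cycle with more than $h$ edges of $L$, which is impossible.

So $a_1\notin N(W)$. Then $N(W)$ contains no vertex of $Z$ and at most one end of each edge of $L$ in $M$. By $(*)$ and (3), $F'$ marks two vertices in each segment owned by $T^-$, including segment $i$. Take the subpath of $P_2$ from $b_1$ to a vertex of segment $i$, other than $t_i$, that is marked by this search as early as possible. Lemma~\ref{hop} gives a path from $b_1$ to a tail other than $a_1$, containing $(L\cap E(H))-e_i$. A link between its ends has at least two edges of $L$, so we again contradict the choice of $h$. This proves (5).

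\medskip
Write $m=ab$, and from now on identify $M$ with its vertex set.

\clm{6}{Each $w\in M$ owns $p$ segments and is adjacent to all other vertices of $F_w\cup N(F_w)$. The set $M$ is a clique, and each vertex of $C$ is adjacent to all of $M$. If $|M|\ge3$, then $p=1$ and $F_w=\{w\}$ for all $w\in M$. The number $p$ depends only on $m$.}

The set $Z$ has at most $2+|Y|+|C|=k+1-2p$ neighbours, so it is empty. A vertex $y\in Y$ has at most $(|Y|+1)+|C|+2=k+2-2p$ neighbours. So if $y$ exists, then $p=1$ and $y$ has all these neighbours. The set $F_a-a$ has at most $k-|Y|$ neighbours, so it is empty if $Y\ne\emptyset$.

By (3), $|N(F_a)|=k$ and $Y\cup C\subseteq N(F_a)$. Suppose $v\in(F_a\cup N(F_a))-a$ is not adjacent to $a$. Take an $L$-cycle in $G+av$ and delete $a$, leaving a path from $v$ to $b$. Remove initial edges of this path as long as they meet $F_a$. Lemma~\ref{tight} now gives a path from $a$ to $b$ in $G$ containing $L-m$, a contradiction. The same arguments apply to $b$. Finally, $a$ and $b$ have exactly $|Y|+|C|=k-1-2p$ common neighbours. This proves (6).

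\medskip
We now \emph{move} a movable edge $e_i$. Put $f=t_i$, $g=s_{i+1}$, $x=x_i$ and $v=y_{i+1}$. Choose distinct vertices of $M$ adjacent to $x$ and $v$, and replace $H[x,v]$ by these two edges and a link. The result $H'$ is an optimal cycle missing $e_i=fg$. We use primes for its objects $M'$, $F'_w$ and $p'$. Its segments $i$ and $i+1$ are those containing $x$ and $v$, and its other segments are those of $H$.

The inner vertices of $H[x,v]$ avoid $H'$, so they lie in the sets $F'_w$. If $|M'|=2$, those on the side of $f$ lie in $F'_f$, so $x$ is adjacent to $f$ by (6); likewise $v$ is adjacent to $g$. If $|M'|\ge3$, they all lie in $M'$. In either case $x$ and $v$ have distinct neighbours in $M'$. Also $M\cap M'=\emptyset$, since a vertex of $M$ outside $H'$ does not own segment $i$ and so is not adjacent to $f$.

\clm{7}{Let $w\in M$, $w'\in M'$ and $j\ne i,i+1$. If $w$ does not own segment $i$ and $w'$ does not own segment $i+1$, then no neighbour of $w$ precedes a neighbour of $w'$ in segment $j$. The same holds with $w$ and $w'$ exchanged.}

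Here ownership refers to $H$ for $w$ and to $H'$ for $w'$. The vertex $x$ has a neighbour in $M-w$, and $v$ has one in $M'-w'$. Suppose a neighbour $z$ of $w$ precedes a neighbour $z'$ of $w'$. Follow $H$ from $v$ to $z$, pass through a link in $M$ to $x$, follow $H$ back to $z'$, and pass through a link in $M'$ to $v$. This is an $L$-cycle. The other statement is symmetric.

\clm{8}{Suppose $|M'|=2$. If segment $i$ of $H$ is owned, then $y_i=t_i$. If segment $i+1$ is owned, then $x_{i+1}=s_{i+1}$.}

If segment $i$ is owned and $y_i\ne f$, then $y_i\in F'_f$. By (6), the owner, being adjacent to $y_i$, is adjacent to $f$. This contradicts the definition of $y_i$. The other statement is symmetric.

\medskip
Call a vertex of $M$ or $M'$ \emph{spare} if it owns neither segment $i$ nor segment $i+1$ of its cycle.

\clm{9}{If one of $M,M'$ has a spare vertex, then the other has none, and its vertices each own at least two segments. If a spare vertex of $M$ owns segment $j$, then $x_j\ne s_j$ or $y_j\ne t_j$.}

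Let a spare $w\in M$ own segment $j$. By (7), in this segment a vertex of $M'$ not owning segment $i+1$ has no neighbour after $x_j$, and one not owning segment $i$ has no neighbour before $y_j$. So no vertex of segment $j$ is adjacent to all of $M'$. The segment is therefore owned in $H'$, by a vertex that is not spare and whose interval lies in $H[s_j,x_j]$ or $H[y_j,t_j]$. This gives the last assertion. It also gives $p'\ge2$, and hence $|M'|=2$. If one of $f,g$ is spare, then the other owns all the segments of $w$ and one more, so $p'>p$. These arguments are symmetric in $M$ and $M'$, so both having spare vertices would give $p'>p>p'$.

\clm{10}{$|M|=2$ and every segment is owned.}

First consider any move of $e_i$ in which segment $i$ is unowned. Then $M$ has a spare vertex, so by (9), $f$ owns segment $i$ of $H'$ and $g$ owns segment $i+1$. Since $f$ has no neighbour in $M$, the last marked vertex of segment $i$ of $H'$ is $x$. Hence $x\ne s_i$. Also $m$ is movable in $H'$, and $x$ is not the last vertex of its segment. By (8), moving $m$ gives an optimal cycle missing $m$ whose clique has at least three vertices. So $p=1$ by (6).

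It follows that no segment has $y_j=s_j$, since the last of a maximal sequence of such segments would give a move as above with $x=s_i$. By symmetry, no segment has $x_j=t_j$.

Now suppose (10) fails. Whether some segment is unowned or $|M|\ge3$, we conclude that $p=1$ and that $M$ has a spare vertex for some move. As $p=1$, every $e_i$ is movable. Every move has $|M'|=2$, since otherwise $M'$ has a spare vertex and (9) gives $p\ge2$. By (8), every owned segment has $x_j=s_j$ and $y_j=t_j$. This contradicts the last assertion of (9), and proves (10).

\medskip
Thus $k=2p+1$, and $e_i$ is movable exactly when segments $i$ and $i+1$ have different owners. After the move, $f$ owns segment $i$ and $g$ owns segment $i+1$, and (8) always applies.

For the next two claims, suppose that $a$ owns segments $i-1$ and $i$, while $b$ owns segment $i+1$. Then $h\ge4$. Let $H'$ arise by moving $e_i$. Let $H^\circ$ arise from $H$ by replacing $H[x_{i-1},y_{i+1}]$ with the path $x_{i-1}aby_{i+1}$. Put $q=t_{i-1}$ and $Q=H[q,g]$. Then $H^\circ$ and $Q$ are disjoint and together contain $L$.

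\clm{11}{$f$ does not own segment $i-1$ of $H'$.}

Suppose it does. Then $p$ of the $2p-1$ segments of $H^\circ$ are segments of $H'$ owned by $g$; call these \emph{special}. Run a complete search from $q$, using the segments of $H^\circ$ and segment $i$ of $H$, with all other vertices except $q$ and $g$ free.

Suppose it marks a special segment, and let $z$ be such a mark made as early as possible. Choose a neighbour $z'\ne z$ of $g$ in the same segment. Delete the part of that segment between $z$ and $z'$ from $H^\circ$, and add $z'g$ and $Q-q$. This path from $z$ to $s_i$ is ready at $z$. Lemma~\ref{hop} and the edge $qs_i$ give an $L$-cycle, a contradiction.

So no special segment is marked. Every neighbour of $g$ other than $f$ lies in a special segment or in $F'_g\setminus(V(H')\cup\{g\})$. Each component of the latter set consists of free vertices and, by $(*)$, has a neighbour in a special segment. Hence $g\notin N(F)$, where $F$ is the final set of the search. Thus $|N(F)|\le2(p-1)+2<k$, contrary to $(*)$.

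\clm{12}{The supposition before (11) is impossible.}

By (11), $g$ owns segment $i-1$ of $H'$. Move $e_{i-1}=qs_i$ in $H'$ to obtain $H''$. Segment $i+1$ is the same in $H^\circ$, $H'$ and $H''$. If $q$ owned it in $H''$, then $q$ and $g$ would have distinct neighbours in it, and inserting $Q$ into $H^\circ$ would give an $L$-cycle. So $s_i$ owns it.

By (7) for this second move, no neighbour of $s_i$ precedes a neighbour of $g$ in that segment. Hence $g$ is not adjacent to $t_{i+1}$. Since $g$ is adjacent to $y_{i+1}$, we also have $y_{i+1}\ne t_{i+1}$. By (8), $e_{i+1}$ is movable in neither $H$ nor $H'$. So segment $i+2$ is owned by $b$ in $H$ and by $g$ in $H'$. This contradicts (11) with the orientation reversed and $a,b$ exchanged.

\medskip
Consequently the owners alternate around every optimal cycle, and by (8) every segment has $x_j=s_j$ and $y_j=t_j$. Let $T_a$ consist of $a$ and the ends of the segments of $H$ that $a$ owns. It contains exactly one end of each edge of $L$, and $N(F_a)\subseteq T_a\cup\{b\}$.

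Every other $u\in T_a$ is an end of a movable edge $uu'$. After that move, alternation shows that $u$ owns the segments with the same numbers as those that $a$ owned. Their ends lie in $T_a$, so $N(F'_u)\subseteq T_a\cup\{u'\}$. By (2), the only edge from $F'_u$ to $u'$ is $uu'$, and likewise for $F_a$ and $b$. Hence the only edges leaving the union of $F_a$ and all the sets $F'_u$ are those of $L$. So $G-L$ is disconnected and $k=2p+1$ is odd, the final contradiction.
\end{proof}

For arbitrary signatures we need to hop at both ends of a path within a single search. Let $R\subseteq G$ be a path $P$, or the disjoint union of a path $P$ and a cycle $D$. Let $L\subseteq E(R)$ contain an edge of each component; here $L$ need not be independent. The segments are the components of $R-L$, and those containing the ends of $P$ are the \emph{end segments}. There is one source $z\notin V(R)$, and all other vertices outside $R$ are free. Besides (S1) and (S2) we allow one more step.
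\begin{enumerate}
\item[(S4)] Choose a marked vertex of an end segment and add all vertices beyond it towards that end of $P$.
\end{enumerate}
No step adds a terminal.

\begin{lemma}\label{two}
Suppose such a search marks both end segments. Then either $G$ has an $L$-cycle, or $D$ is present and some cycle contains $L\cap E(P)$ and has at most one vertex in $D$.
\end{lemma}

\begin{proof}
We use induction on the number of steps. If there are none, shorten $P$ and close it through $z$. Otherwise let $A$ be the set of vertices newly added by the last step, and put $F'=F\setminus A$. We may assume that some end segment is not marked by $F'$. Shorten $P$ so that each such segment ends in a neighbour of $A$; the earlier steps remain valid. Let $x$ be such an end, with neighbour $v\in A$, and let $x'$ be the other end. If $x'$ is also such an end, let $v'\in A$ be its neighbour.

Suppose the last step is (S1). If $v'$ is defined, then $v'=v$ closes $P$ to a cycle. Otherwise extend $P$ to $v$ and apply induction. If the last step is (S4), then $v$ lies in the end segment of $x'$, and $xv$ closes the required cycle.

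So $A$ lies between two vertices of a segment $J$ that are marked by $F'$. Suppose first that $v'$ is undefined. Let $v^-$ be a neighbour of $v$ on $J$, on the side towards $x$ if $J\subseteq P$. Replace $vv^-$ by $xv$; if $J\subseteq D$, this absorbs $D$ into the path. Both end segments are now marked by $F'$. The earlier steps remain valid. Indeed, as $v\notin F'$, a step (S2) whose two chosen vertices enclose the edge $vv^-$ had $v$ as one of them, and so becomes a step (S4). Now apply induction.

Finally suppose $v'$ is defined. If $J\subseteq D$ and $v=v'$, close $P$ through $v$. If $J\subseteq D$ and $v\ne v'$, replace $J[v,v']$ in $D$ by $P$ and the edges $xv,x'v'$. If $J\subseteq P$ and $v'$ is strictly closer to $x$ than $v$ is, then $P[x,v']$, $P[v,x']$ and these two edges form the required cycle. In the remaining case, make the replacement of the previous paragraph at both ends and apply induction.
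\end{proof}

\begin{lemma}\label{2k}
Let $k\ge3$, let $G$ be a $2k$-connected signed graph, and let $S$ be a set of $k$ independent edges, none parallel to another edge. If $S$ is tied, then $G-S$ is balanced.
\end{lemma}

\begin{proof}
We may add signed edges between nonadjacent vertices as long as $S$ stays tied, so assume that no more can be added. Let $T$ be the set of ends of edges of $S$. Every nonempty set disjoint from $T$ has at least $2k$ neighbours. By Theorem~\ref{LW}, some $S$-cycle avoids any two given vertices outside $T$. The segments of an $S$-cycle $D$ are the $k$ components of $D-S$.

\clm{1}{No negative cycle $C$ has at most one vertex in an $S$-cycle $D$.}

Otherwise, for this $C$, choose $D$ and a path $Q$ from $C$ to a vertex $w\in V(D)$ with $Q$ as short as possible; $Q$ may be trivial. Run a complete search with sources $V(C\cup Q)-w$ and all other vertices outside $D$ free. Its final set has at least $2k$ neighbours, so it marks two vertices in each segment. Let $x\ne w$ be a vertex in the segment of $w$ marked as early as possible. Delete the part of that segment between $w$ and $x$, and apply Lemma~\ref{hop} at $x$. We get a path containing $S$ from a source $u$ to $w$, with no inner vertex in $C\cup Q$. If $u\notin V(Q)$, then $Q$ and the two arcs of $C$ complete it to $S$-cycles of opposite signs. If $u\in V(Q)$, then $Q[u,w]$ completes it to an $S$-cycle contradicting the choice of $Q$.

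\clm{2}{Let $z\notin T$ and let $D$ be an $S$-cycle avoiding $z$. There is a set $F\ni z$ disjoint from $T$, with $N(F)\subseteq V(D)$ and $|N(F)|=2k$, such that after switching every edge meeting $F$ is positive.}

Consider all switchings that make the edges of $D-S$ positive, and all searches from $z$ by (S1) and (S2) that use only positive edges, with the other vertices outside $D$ free. Choose them to maximize $|F|$, and then the number of marked vertices. Since $S$ is tied, no $S$-cycle has exactly one negative edge outside $S$.

Suppose $e=vw$ is negative and $v\in F$. We apply Lemma~\ref{two} in the graph formed by $S$, the positive edges, and a subdivision of $e$. If $w\in F$, subdivide $e$ as $vv^*w^*w$, and take $P=v^*w^*$, the cycle $D$, and $L=S\cup\{v^*w^*\}$. The lemma gives either an $S$-cycle whose only negative edge outside $S$ is $e$, or a cycle contradicting (1). So $w\notin F$. Also $w$ is not free, since otherwise we could switch at $w$ and add it to $F$.

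Thus $w$ lies in a segment $J$. Suppose $J$ has a marked vertex $x\ne w$. Subdivide $e$ as $vw^*w$. Obtain $P$ from $D$ by deleting the edge of $J$ leaving $w$ towards $x$ and adding $ww^*$, and take $L=S\cup\{ww^*\}$. As $w\notin F$, the search remains valid, with some steps (S2) becoming (S4). Lemma~\ref{two} again gives a forbidden $S$-cycle. So no vertex of $J-w$ is marked.

If another vertex of $J$ has a neighbour in $F$, then the joining edge is negative, and the same argument shows that $w$ is not marked either. Switching at $V(J)$ would then increase the number of marked vertices. So $J\cap N(F)=\{w\}$.

We have shown that $N(F)\subseteq V(D)$, and that a segment joined to $F$ by a negative edge has only one vertex in $N(F)$. By maximality, every other segment has at most two. Since $|N(F)|\ge2k$, claim (2) follows.

\clm{3}{Each $v\in F$ is adjacent to all other vertices of $F\cup N(F)$, and $N(F)=T$.}

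Suppose $w\in F\cup N(F)$ is distinct from and not adjacent to $v$, and add a positive edge $vw$. Let $D'$ be any $S$-cycle through it. Take the maximal subpath of $D'$ that contains $vw$ and all of whose edges meet $F$. At least one of its two end edges differs from $vw$; write that edge as $ay$, with $a\in F$ and $y\in N(F)$. Delete the edges and inner vertices of the subpath from $D'$, and apply Lemma~\ref{tight} in $G$. Together with $ay$, the resulting path is an $S$-cycle of $G$ with the same negative edges as $D'$. So $S$ is still tied in $G+vw$, a contradiction.

Now suppose $x\in N(F)\setminus T$. Apply (2) to an $S$-cycle avoiding $z$ and $x$. The resulting set contains both vertices, so by what we just proved $x$ and $z$ have the same closed neighbourhood, namely $F\cup N(F)$. Then $F\cup\{x\}$ has only $2k-1$ neighbours, a contradiction. This proves (3).

\medskip
Thus every vertex outside $T$ is adjacent to all of $T$, and the edges meeting any one component of $G-T$ form a balanced graph. Since $|V(G)|>2k$, we may fix $z\notin T$ and switch so that its edges to $T$ are positive.

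Let $z'\notin T$, and let $u,v\in T$ belong to different edges of $S$. The graph $G-\{z,z'\}$ is $(2k-2)$-connected. A new edge $uv$ is not blocked in it: if $k=3$ then $j=2$, and if $k\ge4$ the graph is $(k+2)$-connected. By Observation~\ref{blocked}, this graph has a path from $u$ to $v$ containing $S$. Closing that path through $z$, through $z'$, or by an edge $uv$ of $G$ always gives the same sign.

Hence all edges of $G[T]-S$ are positive, and all edges from $z'$ to $T$ have the same sign. Switching at each such $z'$ as needed, we make the latter edges positive. Every remaining edge outside $S$ lies in a positive triangle with two positive edges, and so is positive. Thus $G-S$ is balanced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Observation~\ref{blocked}, no $S$-cycle uses an edge of $B$. So if $G-S-B$ is balanced, switching it to be all positive shows that $S$ is tied. The converse is Observation~\ref{low} in cases (i) and (ii), and Lemma~\ref{2k} in case (iii).

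It remains to show that $B=\emptyset$ in cases (ii) and (iii). This follows from Observation~\ref{blocked} whenever $G$ is $(k+2)$-connected, which covers (iii), and (ii) with $\varphi\ge1$. When $\varphi=0$, hypothesis (ii) says no more than (i); we regard that situation as belonging to case (i) only, so the final sentence of the theorem is asserted for (ii) with $\varphi\ge1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} J. A. Bondy and L. Lov\'asz, Cycles through specified vertices of a graph, \emph{Combinatorica} 1 (1981), 117--140.
\bibitem{DN} M. DeVos and K. Nurse, Cycles through two edges in signed graphs, arXiv:2306.05574.
\bibitem{EG} P. L. Erd\H{o}s and E. Gy\H{o}ri, Any four independent edges of a 4-connected graph are contained in a circuit, \emph{Acta Math. Hungar.} 46 (1985), 311--313.
\bibitem{HT} R. H\"aggkvist and C. Thomassen, Circuits through specified edges, \emph{Discrete Math.} 41 (1982), 29--34.
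\bibitem{J} F. Joos, Parity linkage and the Erd\H{o}s--P\'osa property of odd cycles through prescribed vertices in highly connected graphs, \emph{J. Graph Theory} 85 (2017), 747--758.
\bibitem{KY} T. Kano and Y. Yamaguchi, A linear-time algorithm for finding an odd/even cycle through two specified vertices, arXiv:2604.23169.
\bibitem{K} K. Kawarabayashi, One or two disjoint circuits cover independent edges: Lov\'asz--Woodall conjecture, \emph{J. Combin. Theory Ser. B} 84 (2002), 1--44.
\bibitem{KP} P. Knappe and M. Pitz, Circuits through prescribed edges, arXiv:1810.09323.
\bibitem{L1} L. Lov\'asz, Problem 5, \emph{Period. Math. Hungar.} 4 (1974), 82.
\bibitem{L2} L. Lov\'asz, \emph{Combinatorial Problems and Exercises}, North-Holland, 1979.
\bibitem{S} D. P. Sanders, On circuits through five edges, \emph{Discrete Math.} 159 (1996), 199--215.
\bibitem{W} D. R. Woodall, Circuits containing specified edges, \emph{J. Combin. Theory Ser. B} 22 (1977), 274--278.
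\end{thebibliography}

\end{document}
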